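\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rq}[Thm]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\UU}{\mathcal U}
\newcommand{\XX}{\mathcal X}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Lie}{\operatorname{Lie}}

\title{Reduction theory over an arbitrary field of constants,\\ and bounded generation of isotropic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
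\maketitle

\begin{abstract}
Let $K$ be the function field of a curve over an infinite field $\F$, of any characteristic and possibly imperfect. We establish reduction theory for every isotropic, simply connected, absolutely almost simple $K$-group. For any finite non-empty set of places and any congruence subgroup, the quotient of the product of Bruhat--Tits buildings lies at bounded distance from the sectors that point to rational parabolic subgroups of bounded height. In place of compactness we show that deep horospheres are generically indistinguishable. As an application, for an isotropic simple group $G$ over any field $k$, every element of Tits' group $G(k)^+$ is a product of a number of unipotent elements bounded in terms of the type of $G$. Hence Tits' simple groups are uniformly simple, and the commutator width of a central division algebra is bounded in terms of its degree.
\end{abstract}

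\section{Introduction}

Let $C$ be a smooth projective geometrically integral curve over a field $\F$, with function field $K$, and let $A$ be the ring of functions regular away from a closed point $\infty$. The model for the results of this article is the following theorem of Serre, in which $\F$ is arbitrary.

\begin{Thm}\cite[Ch.~II, Th.~9]{S}
The quotient of the Bruhat--Tits tree at $\infty$ by $\mathrm{GL}_2(A)$ consists of a graph of finite diameter, to which one ray is attached for each element of $\mathrm{Pic}(A)$.
\end{Thm}

When $\F$ is finite, the corresponding statement for all semisimple groups is the reduction theory of Behr and Harder \cite{Be,H2}. Its geometric form is due to Bux, K\"ohl and Witzel.

\begin{Thm}\cite[Prop.~13.6]{BKW}\label{thm finite}
Let $\F$ be finite and let $\Gamma$ be an $S$-arithmetic subgroup of an isotropic absolutely almost simple $K$-group. Then the associated building is covered by the $\Gamma$-translates of a bounded neighbourhood of finitely many sectors.
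\end{Thm}

The proof uses the finiteness of $\F$ in an essential way: a bounded family of bundles has finitely many members defined over $\F$, so they all lie at bounded distance from one of them. Over an infinite field, two members of a bounded family might be isomorphic over $A$ only through maps with very large poles.

The results available for infinite $\F$ therefore concern special groups. Soul\'e \cite{So} and Margaux \cite{Ma} found a fundamental domain when $A=\F[t]$ and the group is defined over $\F$. Harder \cite{H1} bounded the degrees of Borel reductions for split groups, and Behrend \cite{Bd} constructed the canonical parabolic reduction for reductive group schemes. Mason \cite{M} gave an elementary approach to $\SL_2$, and Bravo and Loisel \cite{BL} described cuspidal sectors for split groups. Recent work on groups of type $A$ includes \cite{ABS,BC}.

Our starting point is the study of $\mathrm{SU}(3)$ by Arenas-Carmona, Bravo, Loisel and Lucchini Arteche \cite{ABLL}. In characteristic different from $2$, and for one non-split place, they show that the quotient of the tree is a ``body'' with one ray attached for each element of a Picard group. For infinite $\F$ they leave open whether the body is bounded. They present their work as a step towards quasi-split groups of any rank, and they also ask about several places.

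The goal of this article is to prove the analogue of Theorem \ref{thm finite} over an infinite field, for all isotropic groups and all finite sets of places. The group need not be quasi-split, and its anisotropic kernel is the main difficulty. Since congruence conditions are allowed, the result also has consequences for algebraic groups over fields.

\section{Context and main results}

Except in Theorem \ref{thm width} and its corollary, $\F$ is infinite. Let $G\subset\SL_N$ be a simply connected, absolutely almost simple, $K$-isotropic group. Fix a maximal $K$-split torus $T$, with centralizer $M$, and opposite minimal parabolic subgroups $P=MU$ and $MU^-$. Let $\Delta$ be the set of simple relative roots and let $\aaa^+\subset\aaa=X_*(T)\otimes\mathbb R$ be the closed dominant chamber. For a field $k\supset K$, let $G(k)^+$ be the group generated by $U(k)$ and $U^-(k)$. Any other pair of opposite proper parabolic $k$-subgroups gives the same group \cite[Prop.~6.2]{BoT2}.

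Let $\A$ be the ring of adeles of $K$. A \emph{level subgroup} is a product $\KK=\prod_v\KK_v$ of bounded open subgroups of the $G(K_v)$, with $\KK_v=G(\OO_v)$ for almost all $v$. Let $S$ be a finite set of places containing a place $\infty$, and put
\[\Gamma=G(K)\cap\prod_{v\notin S}\KK_v,\qquad \KK^\infty=\prod_{v\neq\infty}\KK_v .\]
Fix a non-constant $t\in K$ whose only pole is $\infty$. For a cocharacter $\theta$ of $T$, we regard $\theta(t)$ as an element of $G(K_\infty)\subset G(\A)$. The \emph{height} of a minimal parabolic $K$-subgroup is the logarithmic height, in Pl\"ucker coordinates, of the Lie algebra of its unipotent radical.

Let $X=\prod_{v\in S}X_v$ be the product of the Bruhat--Tits buildings. We speak of $X$ only when these are defined, for instance if $\F$ is perfect or $G$ is quasi-split \cite{BrT2}. Theorem \ref{thm adelic} below needs no such proviso.

Choose $x_0\in X$ whose component at $\infty$ lies in an apartment on which $T(K_\infty)$ acts by translations. The translation vector of $\theta(t)$ is linear in $\theta$. So each $\theta\in\aaa^+$ defines a ray issuing from $x_0$, with that velocity, whose end is fixed by $P(K_\infty)$. For $P'=\gamma P\gamma^{-1}$ with $\gamma\in G(K)$, consider the ray of $X_\infty$ that issues from $x_0$, has the same speed, and is asymptotic to the $\gamma$-translate of this ray. Let $Q_{P'}(\theta)\in X$ be its point at time $1$, the other components being those of $x_0$. We call $Q_{P'}(\aaa^+)$ the \emph{sector} of $P'$.

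\begin{Thm}\label{thm main}
There is a constant $L$ with the following properties, where $\mathcal P_L$ denotes the set of minimal parabolic $K$-subgroups of height at most $L$.
\begin{enumerate}
\item The $\Gamma$-translates of the $L$-neighbourhood of $\bigcup_{P'\in\mathcal P_L}Q_{P'}(\aaa^+)$ cover $X$.
\item For every $R$ there is $R'$ such that the following holds. Let $P_1,P_2\in\mathcal P_L$ and $\gamma\in\Gamma$, and assume that $d(\gamma Q_{P_1}(\theta_1),Q_{P_2}(\theta_2))\le R$. Then $\|\theta_1-\theta_2\|\le R'$, and $\gamma P_1\gamma^{-1}$ and $P_2$ lie in a common parabolic subgroup of type $\{a\in\Delta:\langle a,\theta_1\rangle\le R'\}$.
\end{enumerate}
\end{Thm}

Over a finite field the set $\mathcal P_L$ is finite, so assertion 1 is the counterpart of Theorem \ref{thm finite}. Over an infinite field there may be infinitely many cusps. The theorem says that they all begin at bounded distance from one base point, and that nothing else goes to infinity.

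Theorem \ref{thm main} follows from an adelic statement. Put $G(\A)^+=\{g\in G(\A):g_v\in G(K_v)^+\text{ for all }v\}$.

\begin{Thm}\label{thm adelic}
For every level subgroup $\KK$ there are a bounded set $B\subset G(K_\infty)$ and a constant $L$ such that every $g\in G(\A)^+$ satisfies
\[g\in G(K)^+\cdot r\,\theta(t)\,\beta\cdot\KK^\infty .\]
Here $\theta$ is a dominant cocharacter, $r,\beta\in B$, and $r\in\gamma M(K_\infty)$ for some $\gamma\in G(K)$ with $\gamma P\gamma^{-1}\in\mathcal P_L$. If $g$ ranges over a bounded subset of $G(\A)^+$, then $\theta$ remains bounded.
\end{Thm}

The last assertion is strong approximation with a uniform bound on the pole at $\infty$ (compare \cite[\S5]{Gi}). Applied to constant groups over $\PP^1$, it gives the following result.

\begin{Thm}\label{thm width}
For every connected Dynkin diagram $\mathsf D$ there is an integer $N(\mathsf D)$ with the following property. Let $k$ be any field, let $G$ be a semisimple $k$-group of absolute type $\mathsf D$, and let $U^+$ and $U^-$ be the unipotent radicals of two opposite proper parabolic $k$-subgroups. Then every element of $G(k)^+$ is a product of at most $N(\mathsf D)$ elements of $U^+(k)\cup U^-(k)$.
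\end{Thm}

If $G(k')=G(k')^+$ for all extensions $k'/k$, a bound for the given group can be obtained from generic points. This condition fails in general (see \cite{Gi}), and we know of no earlier bound without it.

\begin{Cor}\label{cor width}
\begin{enumerate}
\item If $|k|\ge4$ and $g\in G(k)^+$ is not central, then every element of $G(k)^+$ is a product of at most $N'(\mathsf D)$ conjugates of $g^{\pm1}$ under $G(k)^+$.
\item For every $n$ there is $c(n)$ such that, in every central division algebra $D$ of degree $n$, every element of $[D^\times,D^\times]$ is a product of at most $c(n)$ commutators.
\end{enumerate}
\end{Cor}

The proof of Theorem \ref{thm adelic} has two parts. In \S\S\ref{sec RR}--\ref{sec siegel} we move an adelic point into a Siegel set. We follow Harder's reduction to rank one \cite{H2}. In rank one we use Dirichlet approximation with scalar denominators, the idea behind the bounds of Cassels and Pfister for small zeros of quadratic forms \cite{Ca,Pf}. This leaves a component in $M(\A)$, for which no compactness criterion is available.

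In \S\ref{sec horo} we deal with this component. We show that a set contains the generic points of one deep horosphere if and only if it contains those of every deep horosphere, for a root group or for its opposite. The resulting notion of a generic point is invariant under both root groups, so it plays the role of Haar measure. This is an algebraic counterpart of the equidistribution of expanding horospheres.

\begin{Rq}
We do not treat $K$-anisotropic groups, so Godement's compactness criterion over an infinite field is not settled here. Our constants are not explicit. Theorem \ref{thm main} describes the quotient only up to bounded distance, whereas \cite{ABLL} determines the valencies along the rays.
\end{Rq}

\section{Notations and preliminaries}

\subsection{Adeles and heights}

We normalize $\log|x|_v=-\deg(v)\,v(x)$, and we put $\deg\xi=\sum_v\log|\xi_v|_v$ for an idele $\xi$. Thus $\deg$ vanishes on $K^\times$. Put $\kappa=\log|t|_\infty=[K:\F(t)]$. A subset of $G(\A)$ is \emph{bounded} if it lies in a product $\prod B_v$ of bounded sets with $B_v=G(\OO_v)$ for almost all $v$. For such a set and a level subgroup $\KK$, there is a level subgroup $\KK'\subset\KK$ with $b^{-1}\KK'b\subset\KK$ for all $b$ in the set.

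For $m\in M(\A)$, define $\mu(m)\in\aaa$ by $\langle\psi,\mu(m)\rangle=\deg\psi(m)$ for all $K$-characters $\psi$ of $M$. In particular $\mu(\theta(t))=\kappa\theta$.

Given a representation of $G$, we fix a basis of $T$-weight vectors and put $h(x)=\sum_v\max_i\log|x_i|_v$. We apply this to $G(\A)$-translates of non-zero rational vectors. The function $h$ takes integer values and is non-negative on rational vectors. It changes by $O(1)$ under a bounded subset of $G(\A)$.

Let $e\in\bigwedge^{\dim U}\Lie G$ generate $\bigwedge^{\dim U}\Lie U$. It is fixed by $U$, it spans its $T$-weight space, and $M$ acts on it by a character $\chi$. The height of $\gamma P\gamma^{-1}$ is $h(\gamma e)$. For $a\in\Delta$, define $e_a$ and $\chi_a$ in the same way from the maximal standard parabolic subgroup omitting $a$. On $T$, the character $\chi_a$ is a positive multiple of a fundamental weight, and $\chi$ is a combination of the $\chi_a$ with positive coefficients.

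An adelic lattice $\Lambda$ in a $K$-vector space $V$ defines a vector bundle on $C$, which we push forward to $\PP^1$ by $t$. Then
\[H^0(\Lambda)=V(K)\cap\Lambda,\qquad H^1(\Lambda)=V(\A)/(V(K)+\Lambda).\]
The \emph{slopes} of $\Lambda$ are the degrees of its line bundle summands on $\PP^1$. We write $\Lambda(d)$ for the lattice obtained by multiplying the component at $\infty$ by $t^d$, and $h^1=\dim_\F H^1$.

\subsection{Root groups}\label{sec root}

For the facts below see \cite{BoT1} and \cite[\S3.3]{CGP}. Let $a$ be a non-divisible relative root, and choose an ordering for which it is simple. Put $b=2a$ if this is a root, and $b=a$ otherwise. Let $\lambda$ be the coroot of $b$. By \cite[Th.~7.2]{BoT1}, it comes from a homomorphism $\SL_2\to G$ that maps the two root groups into $U_{\pm b}$. Let $n_a$ be the image of the Weyl element. Let $G_a$ be the Levi subgroup generated by $M$ and $U_{\pm a}$, and let $E_a(k)$ be the group generated by $U_{\pm a}(k)$. It contains $n_a$ and $\lambda(k^\times)$.

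The groups $V_2=U_b$ and $V_1=U_a/U_b$ are vector groups with linear actions of $M$; the second may be zero. There are $T$-equivariant coordinates $U_a\simeq V_1\times V_2$ in which
\[(x,y)(x',y')=(x+x',y+y'+\phi(x,x')),\qquad\lambda(r)(x,y)\lambda(r)^{-1}=(rx,r^2y),\]
with $\phi$ bilinear. For the root $-a$, the cocharacter $\lambda$ is replaced by $\lambda^{-1}$.

We write $z=\lambda(t)\in G(K_\infty)$. We let $\nu(m)$ be the multiple of $\langle a,\mu(m)\rangle$ normalized by $\nu(z)=1$.

Put $e_-=n_ae$, and let $\chi_-$ be its character. Write $U=U^a\rtimes U_a$. Both $U^a$ and $U_{-a}$ fix $e_-$. The integer $\omega=\langle\chi-\chi_-,\lambda\rangle$ is positive, and
\begin{equation}\label{eq omega}
\deg\chi(m)-\deg\chi_-(m)=\omega\kappa\,\nu(m).
\end{equation}
For $u\in U_a$, the coordinates of $ue_-$ are polynomials in $(x,y)$ that are homogeneous of weight at most $\omega$, where $x$ has weight $1$ and $y$ has weight $2$. By the Bruhat decomposition of $G_a(K)$, every $u\in U_a(K)\smallsetminus\{1\}$ lies in $U_{-a}\,n_aM\,U_{-a}$. Hence the coefficient of $e$ in $ue_-$ is non-zero for such $u$.

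\subsection{Two decompositions}

\begin{Lem}\label{lem iwasawa}
There are bounded sets $\mathfrak B^-\subset U^-(\A)$ and $\mathfrak B^+\subset U(\A)$ such that $G(\A)=U(\A)M(\A)\mathfrak B$, where $\mathfrak B=\mathfrak B^-\mathfrak B^+$.
\end{Lem}

\begin{proof}
We have $G=PU^-U$ over $\overline K$, and $U(K)$ is Zariski dense in $U$. Hence finitely many open cells $PU^-u_j$, with $u_j\in U(K)$, cover the projective variety $P\backslash G$. By properness, $(P\backslash G)(K_v)$ is a union of bounded subsets of these affine charts. For almost all $v$, these subsets can be taken to be the sets of $\OO_v$-points (cf.~\cite[\S6.1]{S2}).
\end{proof}

The next proof is the rank reduction argument of \cite{Ta}.

\begin{Lem}\label{lem tavgen}
Let $k\supset K$ be a field, and put $H_a(k)=M(k)\cap E_a(k)$, a normal subgroup of $M(k)$. Then $M(k)\cap G(k)^+=\prod_{a\in\Delta}H_a(k)$.
\end{Lem}

\begin{proof}
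We omit $k$ from the notation. Since $k$ is infinite, $G_a=U_aU_{-a}U_aM$, and so $E_a=U_aU_{-a}U_aH_a$. Put $H=\prod H_a$ and $\mathcal Y=UU^-UH$, and write $U^-=U^{-a}\rtimes U_{-a}$. As $G_a$ normalizes $U^a$ and $U^{-a}$, we have
\[\mathcal Y=(U_aU_{-a}U_a)(U^aU^{-a}U^a)H.\]
It follows that $E_a\mathcal Y=\mathcal Y$ for every $a\in\Delta$. The groups $E_a$ contain representatives of the simple reflections, so they generate $G(k)^+$. Thus $\mathcal Y=G(k)^+$.

If $m=u_1u_2u_3h_0\in M$, with $u_2\in U^-$ and $h_0\in H$, then $u_2\in P\cap U^-=1$. Hence $mh_0^{-1}\in U\cap M=1$.
\end{proof}

\section{Riemann--Roch and root groups}\label{sec RR}

Fix a root $a$ as in \S\ref{sec root}. Choose adelic lattices $L_i\subset V_i(\A)$ with $\phi(L_1,L_1)\subset L_2$, so that $\UU_0=L_1\times L_2$ is a subgroup of $U_a(\A)$. It can be chosen inside any given level subgroup. For $m\in M(\A)$, put
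\[\UU(m)=m\,\UU_0\,m^{-1},\qquad\Lambda_i(m)=mL_i .\]
Note that $\Lambda_i(z^nm)=\Lambda_i(m)(in)$. In this section, constants may depend on $\UU_0$ but never on $m$.

We say that $u\in U_a(\A)$ has \emph{denominator $(d_1,d_2)$ with respect to $m$} if
\[m^{-1}um\in\sigma_1^{-1}L_1\times\sigma_1^{-2}\sigma_2^{-1}L_2\]
for some integral ideles $\sigma_i$ of $\F(t)$ whose divisors have degree $d_i$ on $\PP^1$. The set on the right is a group, so $u^{-1}$ then has the same denominator.

\begin{Lem}\label{lem estimate}
Assume that $u$ has denominator $(d_1,d_2)$ with respect to $m$, and put $\delta=\nu(m)+d_1+d_2/2$. Then
\[h(m^{-1}ue_-)\le-\deg\chi(m)+\omega\kappa\delta+O(1).\]
If moreover $u\in U_a(K)\smallsetminus\{1\}$, then $\delta\ge-O(1)$.
\end{Lem}

\begin{proof}
Put $u_0=m^{-1}um$, so that $m^{-1}ue_-=\chi_-(m)^{-1}u_0e_-$. By weighted homogeneity,
\[h(u_0e_-)\le\omega\kappa(d_1+d_2/2)+O(1),\]
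and \eqref{eq omega} gives the first assertion. For rational $u\neq1$, the coefficient of $e$ in $m^{-1}ue_-$ lies in $\chi(m)^{-1}K^\times$. Therefore $h(m^{-1}ue_-)\ge-\deg\chi(m)$.
\end{proof}

We use Dirichlet's principle in the following form:
\begin{equation}\label{eq dirichlet}
\parbox{0.85\textwidth}{If $h^1(\Lambda(d))\le d$, then every class in $H^1(\Lambda)$ is represented in $\sigma^{-1}\Lambda$, for some integral idele $\sigma$ of $\F(t)$ whose divisor has degree $d$.}
\end{equation}
Indeed, some non-zero polynomial $s$ of degree at most $d$ sends the class to zero in $H^1(\Lambda(d))$. Take $\sigma=s$ at the finite places and $\sigma=st^{-d}$ at infinity.

\begin{Prop}\label{prop slopes}
All slopes of $\Lambda_i(m)$ are equal to $i\,\nu(m)+O(1)$.
\end{Prop}

\begin{proof}
Multiplying $m$ by a power of $z$, we may assume that $0\le\nu(m)<1$. The character $\det(\cdot\,|V_i)$ restricts on $T$ to a multiple of $a$, so the degree of $\Lambda_i(m)$ is bounded. It is therefore enough to bound the slopes from above, that is, to find $n$ independent of $m$ with $H^0(\Lambda_i(z^{-n}m))=0$.

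A non-zero element of $H^0(\Lambda_2(z^{-n}m))$ has denominator $(0,0)$ with respect to $z^{-n}m$. By Lemma \ref{lem estimate}, $n$ is then bounded. This proves the statement for $i=2$.

Let $0\ne x\in H^0(\Lambda_1(z^{-n}m))$. Then $(x,0)\in y\cdot\UU(z^{-n}m)$ for some $y\in V_2(\A)$. Fix $j\geq0$ and put $d_2=2n-2j$. By the case $i=2$, the number
\[h^1\big(\Lambda_2(z^{-n}m)(d_2)\big)=h^1\big(\Lambda_2(m)(-2j)\big)\]
is bounded in terms of $j$. So it is at most $d_2$ when $n$ is large. Applying \eqref{eq dirichlet} to the class of $y$, we get a rational element with first coordinate $x$ and denominator $(0,d_2)$ with respect to $z^{-n}m$. For this element $\delta<1-j$. If $j$ was chosen large enough, this contradicts Lemma \ref{lem estimate}.
\end{proof}

\begin{Cor}\label{cor absorb}
Given $c$ and a level subgroup $\KK$, there is a bounded set $B\subset G(K_\infty)$ such that:
\begin{enumerate}
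\item $U_a(\A)\,m\subset U_a(K)\,m\,B\,\KK^\infty$ whenever $\nu(m)\ge-c$;
\item $U(\A)\,m\subset U(K)\,m\,B\,\KK^\infty$ whenever $\langle a,\mu(m)\rangle\ge-c$ for all $a\in\Delta$.
\end{enumerate}
\end{Cor}

\begin{proof}
Take $\UU_0\subset\KK$. For a suitable fixed $n$, both groups $H^1(\Lambda_i(z^nm))$ vanish. Hence
\[U_a(\A)=U_a(K)\cdot m\,(z^n\UU_0z^{-n})\,m^{-1},\]
which proves 1. The group $U$ is an iterated semidirect product of the $U_a$, with $a$ positive and non-divisible. So 2 follows by applying this equality to one factor after another.
\end{proof}

\begin{Cor}\label{cor dirichlet}
For every $j\ge0$ there is $n_j$ with the following property. If $\nu(m)\le-n_j$, then every element of $U_a(\A)$ has a left $U_a(K)$-translate with a denominator $(d_1,d_2)$, with respect to $m$, such that $\nu(m)+d_1+d_2/2\le-j$.
\end{Cor}

\begin{proof}
Put $n=\lfloor-\nu(m)\rfloor$, $d_1=n-k$ and $d_2=2k-2j$. By Proposition \ref{prop slopes}, $h^1(\Lambda_2(m)(2d_1+d_2))$ is bounded in terms of $j$. We choose $k$ so that this number is at most $d_2$. Then $h^1(\Lambda_1(m)(d_1))$ is bounded in terms of $k$, so it is at most $d_1$ for large $n$.

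Apply \eqref{eq dirichlet} to the first coordinate. This moves the given element into $V_2(\A)\cdot\lambda(\sigma_1)^{-1}\UU(m)\lambda(\sigma_1)$. Then apply \eqref{eq dirichlet} to the central factor and the lattice $\sigma_1^{-2}\Lambda_2(m)\simeq\Lambda_2(m)(2d_1)$.
\end{proof}

\section{Siegel sets}\label{sec siegel}

\begin{Prop}\label{prop cover}
There is a constant $c$ such that every $g\in G(\A)$ has a left $G(K)^+$-translate of the form $umb$, with $u\in U(\A)$, $m\in M(\A)$, $b\in\mathfrak B$, and $\langle a,\mu(m)\rangle\ge-c$ for all $a\in\Delta$.
\end{Prop}

\begin{proof}
The integers $h((\gamma g)^{-1}e)$, for $\gamma\in G(K)^+$, are bounded below. Replace $g$ by a translate for which the minimum is attained, and write $g=umb$ by Lemma \ref{lem iwasawa}. The minimum is $-\deg\chi(m)+O(1)$.

Suppose that $\nu(m)\le-n_j$ for some $a\in\Delta$. Choose $\gamma\in U_a(K)$ with $\gamma u\in U^a(\A)\,u_1$, where $u_1\in U_a(\A)$ has a denominator as in Corollary \ref{cor dirichlet}. Then
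\[(n_a^{-1}\gamma g)^{-1}e=b^{-1}m^{-1}u_1^{-1}e_-.\]
By Lemma \ref{lem estimate}, this vector has height at most $-\deg\chi(m)-\omega\kappa j+O(1)$. For a sufficiently large fixed $j$, this contradicts minimality.
\end{proof}

The following separation property is proved as in the classical case.

\begin{Prop}\label{prop siegel}
Given $c$ and a bounded set $\mathfrak D\subset G(\A)$, there is $c'$ with the following property. Suppose that $\gamma\,umb=u'm'b'$, where $\gamma\in G(K)$, $u,u'\in U(\A)$, $m,m'\in M(\A)$ and $b,b'\in\mathfrak D$. Suppose also that all simple roots are at least $-c$ on $\mu=\mu(m)$ and on $\mu'=\mu(m')$. Then $\|\mu-\mu'\|\le c'$, and $\gamma$ lies in the standard parabolic subgroup of type $\{a\in\Delta:\langle a,\mu\rangle\le c'\}$.
\end{Prop}

\begin{proof}
Let $w$ be the element of the relative Weyl group with $\gamma\in U(K)\,w\,P(K)$. For $a\in\Delta$, the vector $u^{-1}\gamma^{-1}e_a$ is the sum of a non-zero rational vector of weight $w^{-1}\chi_a$ and of vectors of higher weights. Computing the height of $(\gamma umb)^{-1}e_a$ in two ways, we get
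\[\langle\chi_a,\mu'\rangle\le\langle w^{-1}\chi_a,\mu\rangle+O(1)\le\langle\chi_a,\mu\rangle+O(1).\]
The second inequality holds because $\mu$ is at bounded distance from $\aaa^+$. By symmetry, $\mu'=\mu+O(1)$. Consequently $\langle\chi_a-w^{-1}\chi_a,\mu\rangle=O(1)$.

If $w$ does not fix $\chi_a$, then $\chi_a-w^{-1}\chi_a$ is a non-negative combination of simple roots in which $a$ occurs. So $\langle a,\mu\rangle$ is bounded for such $a$. This is the last assertion.
\end{proof}

\section{Generic points of horospheres}\label{sec horo}

We again fix a root $a$.

\subsection{Large sets}

We call a morphism $Z\to Y$ of integral $\F$-varieties a \emph{fibration} if it is dominant and $\F(Z)$ is purely transcendental over $\F(Y)$. Fibrations are stable under composition. Say that a subset of $Y(\F)$ is \emph{large} if it contains the $\F$-points of a non-empty open subset. Since $\F$ is infinite, we have:
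\begin{equation}\label{eq large}
\text{a subset of $Y(\F)$ is large if and only if its preimage under a fibration is large.}
\end{equation}

A \emph{lattice subgroup} of $U_a(\A)$ is a subgroup $\UU=\prod\UU_v$ with
\[\UU_v=\{(x,y):x\in\Lambda_{1,v},\ y-q_v(x)\in\Lambda_{2,v}\}.\]
Here $\Lambda_1$ and $\Lambda_2$ are adelic lattices, and the $q_v$ are polynomial maps with $q_v(0)=0$, almost all of them zero. The groups $\UU(m)$ are examples. Lattice subgroups are stable under conjugation by $U_a(\A)$, and any two of them contain a third.

We may approximate $q_v$ by a map defined over $K$ without changing $\UU_v$. In the coordinates $(x,y-q_v(x))$ the group law is integral at $v$, because the residue field is infinite. So $\UU$ comes from a smooth group scheme on $C$, which is a central extension of the vector bundle $\Lambda_1$ by the vector bundle $\Lambda_2$.

Assume that $H^0(\Lambda_1)=0$. For every $\F$-algebra $R$, the cohomology sequence shows that $H^1(C_R,\UU)\to H^1(\Lambda_1)\otimes R$ is onto, and that $H^1(\Lambda_2)\otimes R$ acts simply transitively on its fibres. Hence the functor $R\mapsto H^1(C_R,\UU)$ is represented by an affine space $Y(\UU)$, which is a torsor under $H^1(\Lambda_2)$ over $H^1(\Lambda_1)$. Its set of $\F$-points is $U_a(K)\backslash U_a(\A)/\UU$. We note two facts.
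\begin{itemize}
\item If $\UU'\subset\UU$, then $Y(\UU')\to Y(\UU)$ is a fibration, since both maps $H^1(\Lambda'_i)\to H^1(\Lambda_i)$ are onto.
\item For $u\in U_a(\A)$, right multiplication by $u$ is an isomorphism of varieties $Y(u\,\UU u^{-1})\to Y(\UU)$. It is given by twisting with the torsor defined by $u$.
\end{itemize}

\begin{Def}
A subset of $U_a(\A)$ is \emph{large} if it contains the preimage of a large subset of $Y(\UU)(\F)$, for some lattice subgroup $\UU$ with $H^0(\Lambda_1)=0$.
\end{Def}

Large sets are non-empty, and their right translates are large. By \eqref{eq large}, if a set is invariant under $U_a(K)$ on the left and under such a $\UU$ on the right, then largeness can be tested on $Y(\UU)$.

\subsection{Moving denominators}

Fix a non-zero $q\in\F[t]$ and an integer $\ell\ge1$. For $d\ge\deg q+\ell$, put
\[\Sigma_d=\{s\in\F[t]:s\equiv1\bmod q,\ \deg(s-t^d)\le d-\ell\}.\]
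This is an affine space of dimension $d-\ell-\deg q+1$, and $\Sigma_d\Sigma_{d'}\subset\Sigma_{d+d'}$. Its directions are the polynomials $qr$ with $\deg r<\dim\Sigma_d$.

\begin{Lem}\label{lem moving}
Let $\Lambda$ be a vector bundle on $\PP^1$ with $h^1(\Lambda(d))\le\dim\Sigma_d$. Consider the vector bundle over $\Sigma_d$ formed by the pairs $(s,y)$ with $y\in\Lambda/s\Lambda$. The map sending $(s,y)$ to the class $[y/s]\in H^1(\Lambda)$ of the principal part $y/s$ is a fibration.
\end{Lem}

\begin{proof}
For fixed $s$, the classes $[y/s]$ fill the kernel of the surjection $s:H^1(\Lambda)\to H^1(\Lambda(d))$. So our variety maps onto the vector bundle $I=\{(s,\epsilon):s\epsilon=0\}$ over $\Sigma_d$, by a linear map of bundles. In particular $I$ is irreducible.

Consider the open set of those $\epsilon\in H^1(\Lambda)$ for which the linear map $r\mapsto qr\epsilon\in H^1(\Lambda(d))$, defined for $\deg r<\dim\Sigma_d$, is onto. Over this open set, $I$ is a bundle of affine spaces. It remains to see that the open set is non-empty.

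Write $\Lambda$ as a sum of line bundles. The $i$-th summand of $H^1(\Lambda(d))$ is a quotient of $\F((1/t))$ with basis $t^{-1},\dots,t^{-k_i}$, where $\sum k_i\le\dim\Sigma_d$. Take $\epsilon_i=q^{-1}t^{-(k_1+\dots+k_i)}$. The coordinates of $qr\epsilon$ are then the first $\sum k_i$ coefficients of $r$, in some order.
\end{proof}

\subsection{Comparison of horospheres}

Call a set $\XX\subset G(\A)$ \emph{$\KK$-saturated} if $E_a(K)\,\XX\,\KK=\XX$.

\begin{Prop}\label{prop key}
Given $c$ and a level subgroup $\KK$, there is $n_0$ with the following property. Let $m\in M(\A)$ satisfy $|\nu(m)|\le c$, and let $\XX$ be $\KK$-saturated. Then all the following conditions, for $n\ge n_0$, are equivalent:
\begin{align*}
(+_n)&\quad\{u\in U_a(\A):uz^{-n}m\in\XX\}\text{ is large};\\
(-_n)&\quad\{u\in U_{-a}(\A):uz^{n}m\in\XX\}\text{ is large}.
\end{align*}
\end{Prop}

\begin{proof}
It suffices to prove that $(+_n)$ and $(-_{n'})$ are equivalent when $n,n'\ge n_0$ and $|n-n'|\le1$. We construct a variety that is fibred over both horospheres.

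\smallskip\noindent\emph{Step 1: choice of the degrees.}
Choose $q$ and $\ell$, depending only on $\KK$, so that every $f\in\Sigma_d$ satisfies
\begin{equation}\label{eq level}
\lambda(ft^{-d})\in\KK_\infty,\qquad\lambda(f)\in\KK_v\ \text{ for all }v\ne\infty\text{ with }v\nmid f .
\end{equation}
Choose groups $\UU_0\subset\KK$ for the roots $a$ and $-a$. Let $\UU^+=\UU(z^{-n}m)\subset U_a(\A)$ and $\UU^-=\UU(z^{n'}m)\subset U_{-a}(\A)$, with lattices $\Lambda_i^\pm$. By Proposition \ref{prop slopes}, the slopes of $\Lambda_i^\pm$ are $-in+O(1)$.

We choose $d_1$ and $d_2$ such that $2d_1+d_2=n+n'$ and
\begin{equation}\label{eq degrees}
h^1(\Lambda_2^\pm(2d_1+d_2))<\dim\Sigma_{d_2},\qquad h^1(\Lambda_1^\pm(d_1))<\dim\Sigma_{d_1}.
\end{equation}
The left side of the first inequality is bounded, so a bounded $d_2$ of the right parity satisfies it. Then $d_1=n+O(1)$. Hence the left side of the second inequality is also bounded, and this inequality holds once $n_0$ is large. We may also assume that $H^0(\Lambda_1^\pm)=0$. The number $n_0$ depends only on $c$ and $\KK$.

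\smallskip\noindent\emph{Step 2: inversion.}
Let $\Omega^+$ be the open subset $U_a\cap U_{-a}\,n_aM\,U_{-a}$ of $U_a$. For $p\in\Omega^+$, write
\begin{equation}\label{eq bruhat}
p=\iota(p)\,n_am_0\,p',\qquad \iota(p),p'\in U_{-a},\quad m_0\in M .
\end{equation}
The three factors are regular functions of $p$. The map $\iota$ is the transition map between two open cells of $G_a/MU_{-a}$. So it is an isomorphism from $\Omega^+$ onto an open subset $\Omega^-$ of $U_{-a}$.

The maps $\iota$ and $p\mapsto p'$ are $T$-equivariant. The subgroups $U_{\pm b}$ are the fixed schemes in $U_{\pm a}$ of the finite group scheme $\lambda(\boldsymbol\mu_2)$. Therefore both maps send $\Omega^+\cap U_b$ into $U_{-b}$, and $\iota$ identifies $\Omega^+\cap U_b$ with $\Omega^-\cap U_{-b}$. These sets are non-empty.

Let $A$ be the ring of functions regular away from $\infty$; it is a free $\F[t]$-module of finite rank. Fix bases of the spaces $V_i$ for both roots. Choose a non-zero $g_0\in\F[t]$ such that all the preceding objects and identities extend over $A[1/g_0]$, the open sets being dense in each fibre. We also require that, at all places $v\ne\infty$ not dividing $g_0$, we have $m_v\in\KK_v=G(\OO_v)$ and $\UU_v^\pm=U_{\pm a}(\OO_v)$. The polynomial $g_0$ may depend on $m$; it will only impose open conditions.

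\smallskip\noindent\emph{Step 3: the correspondence.}
Let $Z^+$ be the variety of quadruples $\zeta=(s_1,s_2,p,y)$, where the $s_i\in\Sigma_{d_i}$ are prime to each other and to $g_0$, and
\[p=(\xi,\eta)\in U_a(A/s_1^2),\qquad y\in U_b(A/s_2).\]
It is a vector bundle over a non-empty open subset of $\Sigma_{d_1}\times\Sigma_{d_2}$. Put $f=s_1^2s_2$. Lift $\xi$, $\eta$ and $y$ by taking remainders of division by $s_1^2$ and $s_2$. Let $x^+(\zeta)\in U_a(\A)$ be equal to
\[(\xi/s_1,\ \eta/s_1^2+y/s_2)\]
at the zeros of $f$, and to $1$ elsewhere. Modulo $\UU^+$, it equals $\lambda(s_1)^{-1}p\,\lambda(s_1)$ at the zeros of $s_1$ and $y/s_2$ at the zeros of $s_2$, for any local lifts of $p$ and $y$.

The displayed element is a \v Cech cocycle for the covering of $C\times Z^+$ by $\mathrm{Spec}\,A[1/g_0]\times Z^+$ and the complement of the zeros of $f$. Hence $x^+$ induces a morphism $\pi^+:Z^+\to Y(\UU^+)$. Define $Z^-$, $x^-$ and $\pi^-$ in the same way for the root $-a$.

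Consider the open subset of $Z^+$ on which $p$ and $y$ take values in $\Omega^+$. It is non-empty, as one sees over $\overline\F$. The formula
\[\zeta^-=\big(s_1,\ s_2,\ \lambda(s_2)\,\iota(p)\,\lambda(s_2)^{-1},\ s_1^{-4}\iota(y)\big)\]
identifies it with an open subset of $Z^-$. We claim that, for its $\F$-points,
\begin{equation}\label{eq corr}
\lambda(f)\,x^+(\zeta)\,z^{-n}m\,\KK=x^-(\zeta^-)\,z^{n'}m\,\KK ,
\end{equation}
where $\lambda(f)\in E_a(K)$ is embedded diagonally.

At the places not dividing $f$, including $\infty$, this follows from \eqref{eq level}, because $\lambda$ is central in $M$ and $\deg f=n+n'$.

Let $v\mid s_1$. Conjugate \eqref{eq bruhat} by $\lambda(s_1)^{-1}$. The last factor remains integral, and $\lambda(s_1)^{-1}n_a\lambda(s_1)=\lambda(s_1)^{-2}n_a$. Thus
\[\lambda(s_1)^{-1}p\,\lambda(s_1)\,\KK_v=\lambda(s_1)^{-1}\iota(p)\,\lambda(s_1)^{-1}\KK_v .\]
Multiplying on the left by $\lambda(f)$ and using $\lambda(s_2)\in\KK_v$, we obtain $x^-(\zeta^-)_v\,\KK_v$.

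Let $v\mid s_2$. Conjugate the decomposition \eqref{eq bruhat} of $y$ by $\lambda(\sqrt{s_2})^{-1}$. This gives the following identity, all of whose factors are defined over $K_v$:
\[y/s_2=(s_2\,\iota(y))\cdot\lambda(s_2)^{-1}\cdot n_am_0\cdot(s_2\,y').\]
Hence $\lambda(f)\,(y/s_2)\,\KK_v=\big(s_1^{-4}\iota(y)/s_2\big)\KK_v$. This proves \eqref{eq corr}.

\smallskip\noindent\emph{Step 4: the maps $\pi^\pm$ are fibrations.}
By symmetry it is enough to treat $\pi^+$, and we drop the sign. Let $Z_1$ be the variety of pairs $(s_1,\xi)$. By Lemma \ref{lem moving} and \eqref{eq degrees}, the map $Z_1\to H^1(\Lambda_1)$ given by $[\xi/s_1]$ is a fibration. So its base change $Z_1\times_{H^1(\Lambda_1)}Y(\UU)\to Y(\UU)$ is a fibration too.

It remains to show that $Z\to Z_1\times_{H^1(\Lambda_1)}Y(\UU)$ is a fibration. We work over the function field of $Z_1$. The target is then a torsor under $H^1(\Lambda_2)$. Taking as origin the class obtained for $\eta=y=0$, the map becomes
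\[(s_2,y,\eta)\longmapsto[y/s_2]+[\eta/s_1^2]\in H^1(\Lambda_2).\]
The second term maps linearly onto the kernel of the surjection $s_1^2:H^1(\Lambda_2)\to H^1(\Lambda_2(2d_1))$. The composite with this surjection is $(s_2,y)\mapsto[s_1^2y/s_2]$. Since $s_1$ is invertible modulo $s_2$, the latter map is a fibration, by Lemma \ref{lem moving} and \eqref{eq degrees}. Our map is thus a bundle of affine spaces followed by a base change of this fibration, and so it is a fibration.

\smallskip
We can now conclude. By Step 4 and \eqref{eq large}, condition $(+_n)$ says that $x^+(\zeta)z^{-n}m\in\XX$ for a large set of $\zeta\in Z^+(\F)$. Similarly, $(-_{n'})$ says that $x^-(\zeta^-)z^{n'}m\in\XX$ for a large set of $\zeta^-\in Z^-(\F)$. These statements are equivalent by \eqref{eq corr}, since $\zeta\mapsto\zeta^-$ is birational.
\end{proof}

Let $H_a\subset M(\A)$ be the group of adeles whose components lie in the groups $H_a(K_v)$ and are almost all trivial.

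\begin{Prop}\label{prop rank one}
Given $c$ and a level subgroup $\KK$, there is a bounded set $B\subset G(K_\infty)$ with the following property. If $m,m'\in M(\A)$ satisfy $|\nu(m)|,|\nu(m')|\le c$ and $m^{-1}m'\in H_a$, then
\[m'\in E_a(K)\,m\,B\,\KK^\infty .\]
\end{Prop}

\begin{proof}
Let $\XX$ be saturated for some level subgroup. Say that $\XX$ is \emph{$m$-generic} if $(+_n)$, or equivalently $(-_n)$, holds for all large $n$. Every right translate $\XX g$ is again saturated, for a conjugate level subgroup.

For $u_0\in U_a(\A)$, the set in $(+_n)$ for $\XX u_0$ is a right translate of the corresponding set for $\XX$. So $\XX u_0$ is $m$-generic if $\XX$ is. Using $(-_n)$, we get the same for $u_0\in U_{-a}(\A)$. Hence $m$-genericity is preserved by right translation under the group generated by $U_a(\A)$ and $U_{-a}(\A)$. This group contains $h_0=m^{-1}m'$.

On the other hand, $\XX h_0^{-1}$ is $m$-generic if and only if $\XX$ is $m'$-generic, by definition. We conclude that every $m$-generic set is $m'$-generic.

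Now let $n_0$ be given by Proposition \ref{prop key} for $c$ and $\KK$, and take
\[\XX=E_a(K)\,U_a(\A)\,z^{-n_0}m\,\KK .\]
This set satisfies $(+_{n_0})$ for $m$, so it is $m$-generic, and therefore $m'$-generic. By Proposition \ref{prop key} again, it satisfies $(+_{n_0})$ for $m'$. In particular, $\XX$ meets $U_a(\A)z^{-n_0}m'$.

By Corollary \ref{cor absorb}, there is a bounded set $B_1\subset G(K_\infty)$, independent of $m$ and $m'$, such that
\[\XX\subset E_a(K)\,m\,B_1\,\KK\quad\text{and}\quad U_a(\A)z^{-n_0}m'\subset E_a(K)\,m'B_1\,\KK^\infty .\]
Take $B=B_1\KK_\infty B_1^{-1}$.
\end{proof}

\section{Proof of the main results}

\begin{Prop}\label{prop levi}
Given $c$ and a level subgroup $\KK$, there is a bounded set $B\subset G(K_\infty)$ such that every $m\in M(\A)\cap G(\A)^+$ with $\|\mu(m)\|\le c$ lies in $G(K)^+B\,\KK^\infty$.
\end{Prop}

\begin{proof}
Modulo $\KK^\infty\cap M(\A)$, we may assume that almost all components of $m$ are trivial. Write $\Delta=\{a_1,\dots,a_r\}$. By Lemma \ref{lem tavgen}, we have $m=h_1\cdots h_r$ with $h_i\in H_{a_i}$.

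A character of $M$ orthogonal to $a_i^\vee$ has a multiple that extends to $G_{a_i}$, and such an extension is trivial on $U_{\pm a_i}$. Hence $\mu(h_i)\in\mathbb Ra_i^\vee$. The coroots are linearly independent, so each $\mu(h_i)$ is bounded in terms of $c$. We may therefore apply Proposition \ref{prop rank one} to the pairs $(h_1\cdots h_{i-1},\,h_1\cdots h_i)$, for $i=1,\dots,r$. The result follows because $G(K_\infty)$ commutes with $\KK^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm adelic}]
Choose a level subgroup $\KK'\subset\KK$ with $b^{-1}\KK'b\subset\KK$ for all $b\in\mathfrak B\cup\mathfrak B^+$. In this proof, ``bounded'' means bounded independently of $g$.

By Proposition \ref{prop cover}, we may assume that $g=umb$ with $\mu(m)$ at bounded distance from $\aaa^+$. Since $u$ and $b$ lie in $G(\A)^+$, so does $m$. By Corollary \ref{cor absorb}, after a left translation by $U(K)$ we have
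\[g\in m\,\beta_1\,\KK'^{\infty}\,b,\]
with $\beta_1\in G(K_\infty)$ bounded.

Write $m=m_1\theta(t)$, where $\theta$ is a dominant element of the lattice spanned by the cocharacters $\lambda$ of the simple roots, and $\mu(m_1)$ is bounded. We have $\theta(t)\in G(K_\infty)^+$, so $m_1\in G(\A)^+$. By Proposition \ref{prop levi}, there is $\gamma_1\in G(K)^+$ with $\gamma_1m_1\in r_1\KK'^{\infty}$ and $r_1\in G(K_\infty)$ bounded. Hence
\[\gamma_1g\in r_1\,\theta(t)\,\beta_1\,b\,\KK^\infty .\]

It remains to remove the components of $b=b^-b^+$ away from $\infty$. Apply Corollary \ref{cor absorb} with $m=1$ to $U$ and to $U^-$. We get rational unipotent elements $\gamma^\pm$, bounded in $G(\A)$, such that $b^\pm\in\gamma^\pm\KK'$ away from $\infty$. Put $\gamma_2=(\gamma^-\gamma^+)^{-1}$. By the choice of $\KK'$, we have $\gamma_2b\in\KK$ away from $\infty$. Therefore
\[\gamma_2\gamma_1g\in r\,\theta(t)\,\beta\,\KK^\infty,\qquad r=(\gamma_2\gamma_1m_1)_\infty,\quad\beta=\beta_1b_\infty ,\]
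and both $r$ and $\beta$ are bounded.

Put $\gamma=\gamma_2\gamma_1$. Then $\gamma m_1$ is bounded in $G(\A)$, so $h(\gamma e)=h(\gamma m_1e)-\deg\chi(m_1)$ is bounded. This is the condition on $r$.

Finally, suppose that the original element $g$ lies in a given bounded set. Compare its decomposition $g=1\cdot1\cdot g$ with the decomposition $umb$ of its translate. Proposition \ref{prop siegel} shows that $\mu(m)$ is bounded, and hence so is $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
We use three standard facts \cite{BrT1,BrT2}. The group $G(K_v)^+$ is transitive on the chambers of $X_v$. A subset of $G(K_v)$ is bounded if and only if its orbits are bounded. The distance between asymptotic rays of equal speed is non-increasing. The last fact gives
\begin{equation}\label{eq sector}
d\big(Q_{\gamma P\gamma^{-1}}(\theta),\ r\,\theta(t)\,x_0\big)\le d(x_0,rx_0)
\end{equation}
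for $\gamma\in G(K)$, $r\in\gamma P(K_\infty)$ and $\theta$ a dominant cocharacter.

Every point of $X$ is at bounded distance from $gx_0$ for some $g\in\prod_{v\in S}G(K_v)^+$. Apply Theorem \ref{thm adelic} to $g$, viewed as an adele that is trivial outside $S$. The components outside $S$ show that the factor in $G(K)^+$ belongs to $\Gamma$. Assertion 1 now follows from \eqref{eq sector}.

For assertion 2, we may assume that $\theta_1$ and $\theta_2$ are cocharacters, since this moves the points by a bounded amount. Write $P_i=\gamma_iP\gamma_i^{-1}$, and write $\gamma_i^{-1}=u_im_ib_i$ as in Lemma \ref{lem iwasawa}. From $h(\gamma_ie_a)\ge0$ we get upper bounds for all the $\langle\chi_a,\mu(m_i)\rangle$. From $h(\gamma_ie)\le L$ we get a lower bound for $\langle\chi,\mu(m_i)\rangle$. Hence $\mu(m_i)$ is bounded.

The element $r_i=(b_i^{-1})_\infty$ is bounded and lies in $\gamma_iP(K_\infty)$. Put $g_i=r_i\theta_i(t)\in G(K_\infty)$. Then
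\[\gamma_i^{-1}g_i=u_i\cdot m_i\theta_i(t)\cdot b_i',\]
where $b_i'$ is $b_i$ with its component at $\infty$ replaced by $1$. By \eqref{eq sector} and the hypothesis, $g_2^{-1}\gamma g_1$ lies in a bounded subset of $G(\A)$ depending only on $R$. Proposition \ref{prop siegel}, applied to $\gamma_2^{-1}\gamma\gamma_1$, gives assertion 2.
\end{proof}

\section{Applications}

\subsection{Bounded generation}

We use the following consequence of the theorem of Soul\'e and Margaux (\cite{Ma}; see also \cite[Th.~7.2]{Gi}). If $G$ is simply connected, absolutely almost simple and isotropic over a field $k$, then
\begin{equation}\label{eq margaux}
\gamma\in G(k[t])\ \text{ and }\ \gamma(0)=1\quad\Longrightarrow\quad\gamma(1)\in G(k)^+ .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm width}]
A central isogeny induces isomorphisms on unipotent radicals of parabolic subgroups, so we may assume that $G$ is simply connected. By the \emph{length} of an element of $G(k)^+$ we mean its word length with respect to $U^+(k)\cup U^-(k)$.

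We first show that the length is bounded for fixed $k$, $G$ and $U^\pm$. This is clear if $k$ is finite. Otherwise, apply Theorem \ref{thm adelic} with $\F=k$ and $K=k(t)$. Let $\KK_v$ be the kernel of the reduction map $G(\OO_v)\to G(k)$ at the places $t=0$ and $t=1$, and let $\KK_v=G(\OO_v)$ elsewhere.

For $x\in G(k)^+$, let $g_x$ be the adele equal to $x^{-1}$ at $t=1$ and to $1$ elsewhere. These adeles form a bounded subset of $G(\A)^+$. So there is a bounded set $B\subset G(K_\infty)$ such that, for each $x$, some $\gamma_x\in G(K)$ satisfies $\gamma_xg_x\in B\,\KK^\infty$. In other words,
\[\gamma_x\in G(k[t]),\qquad\gamma_x(0)=1,\qquad\gamma_x(1)=x,\]
and the degrees of the entries of $\gamma_x$ are bounded independently of $x$.

Suppose that the lengths of a sequence $x_i$ tend to infinity. Let $k^*$ be a non-principal ultrapower of $k$. Since their degrees are bounded, the $\gamma_{x_i}$ define an element $\gamma\in G(k^*[t])$ with $\gamma(0)=1$. By \eqref{eq margaux}, $\gamma(1)$ is a finite product of elements of $U^\pm(k^*)$. By \L o\'s's theorem, infinitely many $x_i$ have bounded length, which is a contradiction.

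We now make the bound uniform. Let $\mathcal A$ be the automorphism group scheme of the simply connected Chevalley group of type $\mathsf D$, and embed it in some $\mathrm{GL}_{n,\mathbb Z}$. By Hilbert's Theorem 90, every form of this group over a field is a fibre of the twisted family over $\mathrm{GL}_n/\mathcal A$. Pairs of opposite proper parabolic subgroups are parametrized by a scheme of finite type over this base. So all triples $(G,U^+,U^-)$ of type $\mathsf D$ are fibres of one family of finite type over $\mathbb Z$. Consequently, an ultraproduct of such triples over fields $k_i$ is a triple of the same type over the ultraproduct $k^*$ of the $k_i$.

Suppose that the maximal lengths in a sequence of groups $G_i(k_i)^+$ tend to infinity. Fix $j$. For all large $i$, the group $G_i(k_i)^+$ has an element of length exactly $j$, namely an initial segment of a shortest word. Having length exactly $j$ is a first-order property. So the ultraproduct has elements of every finite length, which contradicts the first part of the proof over $k^*$.
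\end{proof}

\begin{proof}[Proof of Corollary \ref{cor width}]
By Theorem \ref{thm width}, an ultraproduct of groups $G_i(k_i)^+$ of type $\mathsf D$ is the group $G(k^*)^+$ of the ultraproduct. For 1, we may assume that the groups are simply connected. If all the $k_i$ have at least four elements, then by Tits' theorem \cite{Ti} every non-central element of $G(k^*)^+$ generates it as a normal subgroup. A sequence of examples requiring more and more conjugates would contradict this, by \L o\'s's theorem.

For 2, take $G=\SL_2(D)$, so that $G(k)^+$ is generated by the elementary matrices. By the theory of the Dieudonn\'e determinant, $\mathrm{diag}(d,1)$ lies in $G(k)^+$ if and only if $d\in[D^\times,D^\times]$. Suppose that elements $d_i\in[D_i^\times,D_i^\times]$, with $D_i$ of degree $n$, require more and more commutators. The ultraproduct $D$ of the $D_i$ is a central division algebra of degree $n$. Let $d\in D$ be the class of $(d_i)$. By Theorem \ref{thm width}, $\mathrm{diag}(d,1)$ is a product of elementary matrices. Hence $d$ is a finite product of commutators, which contradicts \L o\'s's theorem.
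\end{proof}

The first sentence of this proof also shows that the Whitehead group $G(k)/G(k)^+$ commutes with ultraproducts of groups of a given type. In the same way, $SK_1$ commutes with ultraproducts of division algebras of a given degree.

\subsection{An example: special unitary groups}

Let $G=\mathrm{SU}(3)$ be the quasi-split group attached to a separable quadratic extension of $K$, as in \cite{ABLL}. Its $K$-rank is one, so the sectors of Theorem \ref{thm main} are rays. They point to the isotropic lines of bounded height.

For $S=\{\infty\}$ with $\infty$ non-split, the whole quotient graph lies at bounded distance from the images of these rays, all of which start at $x_0$. By assertion 2, the rays leave every bounded set at a uniform rate, and rays of $\Gamma$-inequivalent lines move apart uniformly. This holds however large the Picard group is. The same statements hold in characteristic $2$, at a split place, where the building has dimension two, and for several places at once.

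\end{document}
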